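\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\eps}{\varepsilon}


\begin{document}

\title{K\"ahler--Ricci flow on weakly pseudoconvex manifolds\\ with arbitrary initial metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the existence problem for the K\"ahler--Ricci flow on every complex manifold which admits a smooth plurisubharmonic exhaustion function. The initial K\"ahler metric is arbitrary; it may be incomplete, collapsed at infinity and of unbounded curvature. We give a formula for the maximal existence time, and prove that up to this time there is a canonical solution which is complete for all $t>0$. If the manifold carries a Hermitian metric $h$ with $\Ric h\le -h$, then this solution is immortal for every initial metric, and $t^{-1}\omega(t)$ converges smoothly on compact sets to a complete K\"ahler--Einstein metric. This extends uniformization of open surfaces by Ricci flow to all complex dimensions.
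\end{abstract}

\section{Introduction}
The Ricci flow on open surfaces is now understood in great detail, and our purpose is to show that the main features of that theory persist for K\"ahler metrics in all dimensions. Isenberg, Mazzeo and Sesum \cite{IMS} proved that on an asymptotically conical surface of negative Euler characteristic, $t^{-1}g(t)$ converges to the complete hyperbolic metric in the conformal class, although these metrics have entirely different geometry at infinity. Giesen and Topping \cite{GT} found that no hypothesis on the initial metric is needed. Every metric on a surface starts a flow which is complete for $t>0$, the maximal time is explicit, and $t^{-1}g(t)$ converges to the hyperbolic metric whenever there is one. This flow is unique by \cite{To}.

A connected complex manifold $M$ is called \emph{weakly pseudoconvex} (or weakly $1$-complete) if it has a smooth plurisubharmonic exhaustion function. All Riemann surfaces have this property. So do all holomorphically convex manifolds, among them Stein manifolds, resolutions of K\"ahler cones, and total spaces of degenerating families of compact manifolds over a Stein base. The class also contains noncompact manifolds without nonconstant holomorphic functions, such as Cousin groups. On such a manifold we consider the K\"ahler--Ricci flow
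\begin{equation}
\del_t\omega=-\Ric\omega,\qquad \omega(0)=\omega_0.
\label{eq:krf}
\end{equation}
Writing $\Ric h$ for the Chern--Ricci form of a Hermitian metric $h$, we set
\begin{equation}
T=\sup\{s>0:\ \omega_0-s\Ric h\ge h\ \text{ for some Hermitian metric $h$ on $M$}\},
\label{eq:T}
\end{equation}
with $T=0$ if there is no such $s$. Nothing is required of $h$ at infinity. Our results are the following.

\begin{thm}\label{thm:main}
Let $M$ be weakly pseudoconvex and let $\omega_0$ be any K\"ahler metric on $M$. Then \eqref{eq:krf} has a smooth solution $\omega(t)$ on $M\times[0,T)$ which is complete for every $t\in(0,T)$. If $\omega'(t)$, $0\le t<T'$, is any solution of \eqref{eq:krf}, complete or not, then $T'\le T$ and
\begin{equation}
\int_0^t\log\frac{\omega'(\tau)^n}{\omega(\tau)^n}\,d\tau\le0\qquad\text{on } M\times[0,T'),\quad n=\dim_{\mathbb C}M.
\label{eq:maximal}
\end{equation}
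\end{thm}

\begin{thm}\label{thm:conv}
Suppose in addition that $M$ carries a Hermitian metric $h$, not necessarily complete, with $\Ric h\le-h$. Then $T=\infty$ for every $\omega_0$. As $t\to\infty$, $t^{-1}\omega(t)$ converges smoothly on compact sets to a complete K\"ahler metric $\omega_\infty$ with $\Ric\omega_\infty=-\omega_\infty$, which does not depend on $\omega_0$.
\end{thm}

Property \eqref{eq:maximal} determines $\omega(t)$. The hypothesis of Theorem \ref{thm:conv} is clearly necessary for its conclusion. Pseudoconvexity cannot be omitted from either theorem, since a spherical shell in $\mathbb C^n$, $n\ge2$, has no complete K\"ahler metric at all \cite{Gr}. Taking $h$ to be a small multiple of $\omega_0$ shows that the one-sided bound $\Ric\omega_0\le k\omega_0$, $k\ge0$, already gives an instantaneously complete flow on $[0,1/k)$.

When $M$ is compact, \eqref{eq:T} is the cohomological existence time of Tian and Zhang \cite{TZ}, and both theorems are known \cite{Cao,TZ}. When $n=1$ they reduce to results of \cite{GT}. Earlier work in the noncompact higher dimensional case rests on curvature hypotheses, either for $\omega_0$ or for an auxiliary metric. Chau \cite{Ch} and Lott and Zhang \cite{LZ} treat complete metrics of bounded curvature. Ge, Lin and Shen \cite{GLS} and Huang, Lee and Tam \cite{HLT} construct instantaneously complete flows when $\omega_0$ is bounded, with derivatives, relative to a complete metric with curvature bounds. Lee \cite{Lee} allows any $\omega_0$ on a Stein manifold with a complete metric of uniformly negative holomorphic sectional curvature. Ganguly \cite{Ga} allows certain positive currents as initial data on relatively compact Stein domains whose closures immerse holomorphically in Euclidean space. On bounded pseudoconvex domains, $\omega_\infty$ is the metric of Cheng--Yau and Mok--Yau \cite{CY,MY}. We do not address uniqueness among complete solutions, for which see \cite{HP}.

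The paper is arranged as follows. After some preliminaries, we construct in \S3 approximating flows on sublevel sets of the exhaustion function. These need not have bounded geometry, so we work with metrics of polynomial growth. The main difficulty is to prevent points from coming in from infinity in the limit. In \S4 we do this for the elliptic equation $\omega=\omega_0-s\Ric\omega$ of La Nave and Tian \cite{LNT}, by showing that Green's measures vary in a controlled way along families of solutions. In \S5 we transfer this information to the flow. A Laplace transform in time compares the two equations up to a logarithmic error, and a perturbation of the potential which is large enough to absorb that error turns out to have a controlled effect on the heat operator. No curvature or noncollapsing estimate enters this argument. The maximum principles and heat kernel bounds which we need are collected in the appendix.

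\section{Preliminaries}
From now on $M$ is noncompact and $\rho$ is a smooth plurisubharmonic exhaustion function. We write $dd^c=\sqrt{-1}\del\bar\del$, $df\wedge d^cf=\sqrt{-1}\del f\wedge\bar\del f$, $\Delta f=\tr_\omega dd^cf$ and $\Box=\del_t-\Delta$. For a volume form $\Theta$ we put $\Ric\Theta=-dd^c\log\Theta$, and $R=\tr_\omega\Ric\omega$ is the scalar curvature. The function $\log\det$ is concave on positive forms, and in particular
\begin{equation}
\log(\beta^n/\omega^n)\le\tr_\omega\beta-n\qquad\text{for }\beta>0.
\label{eq:logdet}
\end{equation}
For a fixed K\"ahler metric and along the flow, respectively, the Bochner formula gives
\begin{align}
\Delta|\del f|^2&\ge|dd^cf|^2+2\re\langle\del\Delta f,\del f\rangle+\Ric(\nabla f,\bar\nabla f),\label{eq:boch}\\
\Box|\del f|^2&\le-|dd^cf|^2+2\re\langle\del\Box f,\del f\rangle.\label{eq:pboch}
\end{align}
If a family of metrics satisfies $\del_\lambda\omega=dd^c\phi$, then $(\del_\lambda\Delta)f=-\langle dd^c\phi,dd^cf\rangle$.

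\begin{defn}
Let $\eta\ge0$ be a closed $(1,1)$-form and $s>0$. A smooth volume form $\Omega$ is a subsolution for $(\eta,s)$ if the form $\alpha=\eta/s-\Ric\Omega$ is positive and $\alpha^n\ge\Omega$.
\end{defn}

A subsolution remains one if $\eta$ is increased or $s$ is decreased. If $h$ is as in \eqref{eq:T}, then $s^{-n}h^n$ is a subsolution for $(\omega_0,s)$. Conversely, a subsolution gives such a metric $h=s(\Omega/\alpha^n)^{1/n}\alpha$. Hence $T$ is the supremum of those $s$ for which $(\omega_0,s)$ has a subsolution.

\begin{lem}\label{le:sharp}
If \eqref{eq:krf} has a solution on $M\times[0,s']$, then $s'\le T$.
\end{lem}
\begin{proof}
Let $0<s<s'$, and let $w(\tau)=ae^{-\eps\tau}$ have integral one over $[0,s']$, with $\eps>0$ so small that $a\le1/s$. Define $\Omega$ by $\log\Omega=\int_0^{s'}w\log\omega^n\,d\tau$. Then
\[
-\Ric\Omega=\int_0^{s'}w\,\del_\tau\omega\,d\tau=w(s')\omega(s')-a\omega_0+\eps\int_0^{s'}w\,\omega\,d\tau .
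\]
Thus $\omega_0/s-\Ric\Omega\ge\eps\int w\,\omega\,d\tau$, and $\eps^n\Omega$ is a subsolution by concavity of $\log\det$.
\end{proof}

The \emph{potential} of a flow with initial value $\theta$, relative to a volume form $\Theta$, is $u(t)=\int_0^t\log\big(\omega(\tau)^n/\tau^n\Theta\big)\,d\tau$. It satisfies
\begin{equation}
\omega=\theta-t\Ric\Theta+dd^cu,\qquad \dot u=\log\frac{\omega^n}{t^n\Theta}.
\label{eq:pot}
\end{equation}
For any solution of \eqref{eq:pot} and any $s$, put $Y_s[u]=u+(s-t)\dot u$. We have $\ddot u=-R-n/t$ and $\omega-(s-t)\Ric\omega=\theta-s\Ric\Theta+dd^cY_s[u]$. Taking the trace gives, as in \cite{TZ},
\begin{equation}
\Box Y_s[u]=\tr_\omega(\theta-s\Ric\Theta)-ns/t.
\label{eq:Y}
\end{equation}

\section{Existence}
Let $\alpha$ be a K\"ahler metric on $M$ and let $N$ be a component of a sublevel set $\{\rho<c_*\}$. Let $r$ be a constant multiple of $(c_*-\rho)^{-1/2}$, normalized so that $r\ge3$ on $N$. Then $\log r$ is plurisubharmonic, and
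\[
\gamma:=\alpha+dd^cr^2=\alpha+2r\,dd^cr+2\,dr\wedge d^cr.
\]
Constants in this section may depend on $N$.

\begin{defn}
A tensor on $N$ is tame if it and each of its covariant derivatives, taken and measured with respect to $\alpha$, are bounded by powers of $r$. The space $\calL$ consists of the tame functions which are $O(\log r)$. A model form is a tame closed $(1,1)$-form $\beta\ge c\gamma$, $c>0$. A tame metric is a form $\sigma=\beta+dd^cv\ge r^{-C}\alpha$, where $\beta$ is a model form and $v\in\calL$.
\end{defn}

These notions do not depend on $\alpha$. For families over a compact interval we require uniform constants.

\begin{prop}\label{pr:exist}
{\rm(a)} Let $\beta$ be a model form, $\kappa>0$ and $g\in\calL$. There is a unique $v\in\calL$ such that $\sigma=\beta+dd^cv$ is a tame metric and $\sigma^n=e^{\kappa v+g}\alpha^n$.

{\rm(b)} Let $\Omega$ be a volume form on $M$, let $\beta=\theta-t\Ric\Omega$ be a model form for $t\in[t',t'']$, $t'\ge0$, and let $\beta(t')+dd^cv_0$ be a tame metric, with $v_0\in\calL$. There is a unique $v$, with $v,\dot v\in\calL$, such that $\sigma=\beta+dd^cv$ is a family of tame metrics, $\dot v=\log(\sigma^n/\Omega)$ on $[t',t'']$, and $v(t')=v_0$.

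{\rm(c)} If $g$ or $v_0$ depends affinely on a parameter $\lambda$, then $v$ is smooth in $\lambda$, with tame derivatives.
\end{prop}

We call the K\"ahler--Ricci flows in (b) \emph{tame flows}.

\begin{proof}
We treat (a) and (b) together; in case (a), $\Box$ means $-\Delta$ and $\dot v$ means $0$. Uniqueness follows from \eqref{eq:logdet} and the maximum principle of Lemma \ref{le:mp}.

\emph{Step 1: approximation.} We use a conformal completion, as in Hochard \cite{Ho} and Lee--Tam \cite{LT}. Let $\Phi\ge0$ be smooth on $[0,1)$, zero on $[0,\frac12]$ and equal to $-2\log(1-x)$ near $1$. On $N_L=\{r<L\}$ put $f=\Phi(r/L)$ and $\beta_L=\beta+(e^f-1)\gamma$. Since $(\Phi')^2+|\Phi''|\le Ce^\Phi$, we have, with constants independent of $L$,
\begin{equation}
\begin{gathered}
\beta_L\ge ce^f\gamma,\qquad \pm dd^cf\le C\beta_L,\qquad df\wedge d^cf\le C\beta_L,\\
|\nabla^2f|_\alpha\le r^Ce^f,\qquad |\nabla^k\beta_L|_\alpha\le r^Ce^{(1+k/2)f}\quad(k=0,1,2).
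\end{gathered}
\label{eq:betaL}
\end{equation}
Now let $\sigma=\beta_L+dd^cv$, and consider on $N_L$ the equation $\sigma^n=e^{\kappa v+g+nf}\alpha^n$, respectively $\dot v=\log(\sigma^n/e^{nf}\Omega)$ with $v(t')=v_0$. For fixed $L$, the Hermitian metric $e^f\alpha$ is complete with bounded geometry, and $\beta_L$ is uniformly equivalent to it, with bounded derivatives. We may therefore use the continuity method, respectively short-time existence and continuation, in the H\"older spaces of \cite{CY}. By the Evans--Krylov theory \cite{TWWY,Chu}, it is enough to bound $v$ and $\sigma$ a priori. We shall prove, uniformly in $L$, that
\begin{equation}
|v|+|\dot v|\le C\log r,\qquad r^{-C}e^f\alpha\le\sigma\le r^Ce^f\alpha.
\label{eq:apriori}
\end{equation}
To make the extrema below attained, we add $\pm\delta f$ to each test function and let $\delta\to0$ afterwards. By \eqref{eq:betaL}, this does not affect the estimates.

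\emph{Step 2: the potential.} Let $\zeta=\log(A'+r^2)$, so that $0\le dd^c\zeta\le\gamma/A'$. Given $A$, choose $A'\gg A$. Then $\sigma\le2\beta_L$ at a maximum of $v-A\zeta$, and $\sigma\ge\beta_L/2$ at a minimum of $v+A\zeta$. Since $|\log(\beta_L^n/e^{nf}\alpha^n)|\le C\log r$, the equation gives $|v|\le A\zeta$ in case (a) if $A$ is large. In case (b) the same argument applies with $A(1+t)\zeta$ in place of $A\zeta$. Thus $|v|\le C\log r$. After enlarging $A$ and $A'$, the function $w=v+A\zeta$ satisfies
\[
\log r\le w\le C\log r,\qquad \Box w\ge\tfrac12X-n+\dot v,\qquad\text{where } X=\tr_\sigma\beta_L.
\]
In case (b) we have $|\Box\dot v|=|\tr_\sigma\Ric\Omega|\le CX$ and $X\ge ce^{-\dot v/n}$, so for $A_1$ large,
\[
\Box(\dot v-A_1w)\le-X+A_1(n-\dot v),\qquad \Box(\dot v+A_1w)\ge X+e^{-\dot v/n}+A_1(\dot v-n).
\]
As $|\dot v|\le C\log r$ at time $t'$, the maximum principle gives such a bound at all times.

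\emph{Step 3: the metric.} This is the Aubin--Yau estimate with torsion; compare \cite{TW}. Let $H=\tr_\alpha\sigma$. We use covariant derivatives of the K\"ahler metric $\alpha$, in a unitary frame which diagonalizes $\sigma$. Commuting derivatives of $v$ gives
\[
|\sigma_{k\bar k,i\bar i}-\sigma_{i\bar i,k\bar k}|\le CH+r^Ce^{2f},\qquad
H_i=\sum_k\sigma_{i\bar k,k}+\xi_i,\quad|\xi|_\alpha\le r^Ce^{3f/2}.
\]
Applying $\Delta_\alpha$ to the logarithm of $\sigma^n/\alpha^n$ and using the equation, we obtain
\[
-\Box H\ge\sum_{i,k,l}\sigma^{i\bar i}\sigma^{l\bar l}|\sigma_{i\bar l,k}|^2-(CH+r^Ce^{2f})\tr_\sigma\alpha-r^Ce^f .
\]
By Cauchy--Schwarz the sum is at least $|\del H-\xi|_\sigma^2/H$. Hence, with $\eps=r^{C_1}e^f/H$ for a suitable $C_1$,
\[
-\Box\log H\ge-\eps-C(1+\eps)X-C\eps X^{1/2}|\del\log H|_\sigma .
\]
Following Phong and Sturm \cite{PS}, consider $Q=\log H-f-A_2w+1/w$. At a maximum (with $t>t'$ in case (b)) we have $|\del\log H|_\sigma\le(A_2+1)|\del w|_\sigma+CX^{1/2}$. Also
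\[
-\Box(-A_2w+1/w)=(A_2+w^{-2})\Box w+2w^{-3}|\del w|_\sigma^2 .
\]
If $\eps^2(A_2+1)^2w^3\le1$ at this point, the gradient term is absorbed and we get $(A_2/2-C)X\le C(A_2)\log r$. For large $A_2$ this bounds $X$, and hence it bounds $e^{-f}H\le CX^{n-1}\sigma^n/(e^{nf}\alpha^n)$. If the opposite inequality holds, then $e^{-f}H$ is bounded directly. In either case, and also at $t=t'$, we have $e^{-f}H\le C(A_2)r^{C_2}$ at the maximum, with $C_2$ independent of $A_2$. Taking $A_2\ge C_2$ gives $Q\le C$, so $H\le r^Ce^f$. The lower bound for $\sigma^n$ completes the proof of \eqref{eq:apriori}.

\emph{Step 4: higher derivatives.} On $\{r<L/2\}$, $\sigma$ is K\"ahler, and either it solves the flow or $\Ric\sigma+\kappa\sigma$ is a fixed tame form. Let $\Psi$ be the difference of the connections of $\sigma$ and $\alpha$. Calabi's computation, in the form used in \cite{SW}, gives
\[
\Box|\Psi|_\sigma^2\le-|\nabla\Psi|_\sigma^2-|\bar\nabla\Psi|_\sigma^2+r^C(|\Psi|_\sigma^2+1),\qquad \Box H\le-r^{-C}|\Psi|_\sigma^2+r^C.
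\]
Let $\chi$ be a cutoff function on an $\alpha$-ball of radius $r(x)^{-C}$ about a point $x$. The maximum principle for $\chi^2|\Psi|_\sigma^2+r(x)^{C'}H$, with $C'$ large, bounds $|\Psi|(x)$ by a power of $r(x)$. On a smaller ball, whose radius is again a power of $r(x)$, $\sigma$ is close to a metric with constant coefficients. After a linear change of coordinates and rescaling, Schauder estimates bound every derivative by a power of $r(x)$. Letting $L\to\infty$ proves (a) and (b).

\emph{Step 5: parameters.} By \eqref{eq:logdet} and Lemma \ref{le:mp}, the quotient $(v_\lambda-v_{\lambda'})/(\lambda-\lambda')$ lies between the tame solutions of the linearized problems at $\lambda$ and $\lambda'$. It solves a linear equation with tame coefficients, so it is uniformly tame by Schauder estimates. By uniqueness it converges to the solution of the linearized problem as $\lambda'\to\lambda$. Difference quotients of solutions of linear equations are treated in the same way, which gives the higher derivatives.
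\end{proof}

\begin{lem}\label{le:comp}
{\rm(a)} Let $\sigma$ be a tame metric with $\Ric\sigma+\sigma=\theta/s$. If $\Theta$ is a subsolution for $(\theta,s)$ on $N$ and $\log(\Theta/\sigma^n)\le r^C$, then $\Theta\le\sigma^n$.

{\rm(b)} Let $u$ solve \eqref{eq:pot}, with $\omega$ a tame flow. Suppose that $w-u\le r^C$, that $\omega_w=\theta-t\Ric\Theta+dd^cw>0$, and that $\dot w\le\log(\omega_w^n/t^n\Theta)$. If $w\le u$ initially, then $w\le u$.
\end{lem}
\begin{proof}
By \eqref{eq:logdet}, $(1-\Delta)\log(\Theta/\sigma^n)\le0$ and $\Box(w-u)\le0$. Apply Lemma \ref{le:mp}.
\end{proof}

We now fix the setting for the next two sections. Let $\eta\ge0$ be a closed $(1,1)$-form on $M$, let $\Omega$ be a subsolution for $(\eta,S_*)$, and take $\alpha=\eta/S_*-\Ric\Omega$. Fix $o\in M$ and numbers $\rho(o)<c_0<c_1<\dots\to\infty$. The components $N_j$ of $\{\rho<c_j\}$ which contain $o$ exhaust $M$. An \emph{approximating sequence} for $\eta$ consists of model forms $\theta_j$ on $N_j$, $j\ge1$, such that
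\[
\theta_j\ge\eta,\qquad\text{and}\qquad\theta_j\le\theta_i\ \text{ on }N_i\ \text{ whenever } i<j.
\]
For $0\le s<S_*$, the form $\theta_j-s\Ric\Omega\ge(1-s/S_*)\theta_j+s\alpha$ is a model form. Proposition \ref{pr:exist} therefore gives tame metrics $\sigma_{j,s}$, $0<s<S_*$, and tame flows $\omega_j(t)$, $0\le t<S_*$, with
\[
\Ric\sigma_{j,s}+\sigma_{j,s}=\theta_j/s,\qquad\omega_j(0)=\theta_j.
\]
Let $F_{j,s}=\log(\sigma_{j,s}^n/\Omega)$, and let $u_j$ be the potential of $\omega_j$ relative to $\Omega$. By Lemma \ref{le:comp},
\begin{equation}
0\le F_{j,s}\le F_{i,s},\quad 0\le u_j\le u_i\quad\text{on }N_i\ (i<j),\qquad tF_{j,s}\le u_j(t)\quad(t\le s).
\label{eq:mono}
\end{equation}
The same lemma shows that $F_{j,s}$ is nonincreasing in $s$. Applied to geometric means of volume forms, it shows that $F_{j,s}$ is concave in $1/s$. Finally, $\Box R=|\Ric|^2\ge R^2/n$ implies $\Box(t^2R+nt)\ge0$, so
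\begin{equation}
R(\omega_j(t))\ge-n/t,\qquad\text{that is,}\qquad \ddot u_j\le0.
\label{eq:concave}
\end{equation}
This takes the place of the Aronson--B\'enilan inequality used in \cite{IMS}.

\section{A priori bounds, I}
Fix times $0<2t_0<t_1<t_2<t_3<S<S_*$. From now on constants are independent of $j$, except in statements of tameness and growth in $r$. Here we study the metrics $\sigma_{j,s}$, $s\in[t_0,S]$.

Suppose that $\sigma$ is a tame metric, $g$ is a tame function, and $\Ric\sigma\ge-2\sigma+2\lambda\,dg\wedge d^cg$ for some $\lambda>0$. Let $\phi$ be the tame solution of $(2-\Delta)\phi=2g$. Using $2\lambda y^2-4y\ge-2/\lambda$ with $y=|\langle\del g,\del\phi\rangle|$ in \eqref{eq:boch}, and then Lemma \ref{le:mp}, we find
\begin{equation}
\Delta|\del\phi|^2\ge|dd^c\phi|^2+2|\del\phi|^2-2/\lambda,\qquad |\del\phi|^2\le1/\lambda.
\label{eq:lip}
\end{equation}
Call a tame metric \emph{regular} if $\Ric\sigma+2\sigma$ dominates a model form; each $\sigma_{j,s}$ is regular. For a regular metric we may take $g=r$ above. Since $r$ is subharmonic, the Lipschitz function $\phi$ satisfies $\phi\ge r$. Hence a regular metric is complete, and tame functions grow at most polynomially in its distance function $d$.

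The heat semigroup $P_\tau$ of a regular metric therefore acts on tame functions and satisfies the estimates (H1)--(H4) of the appendix. Put $G_\kappa=(\kappa-\Delta)^{-1}=\int_0^\infty e^{-\kappa\tau}P_\tau\,d\tau$. For a large constant $\kappa=\kappa(n)$, fixed in the next proof, define probability measures $\mu_x$ by $\int g\,d\mu_x=\kappa G_\kappa g(x)$. Then
\begin{equation}
\int\Delta g\,d\mu_x=\kappa\Big(\int g\,d\mu_x-g(x)\Big),\qquad\int d(x,\cdot)\,d\mu_x\le C(n).
\label{eq:mu}
\end{equation}
We write $\|\cdot\|$ for the total variation norm, so that probability measures have norm one.

\begin{lem}\label{le:green}
The following hold for regular metrics and tame functions $f$, with $C=C(n)$.

{\rm(a)} If $|f|+|\Delta f|\le1$, then $\int|dd^cf|^2d\mu_x\le C$.

{\rm(b)} If $0\le\Delta f\le f$, then $f(y)\le Ce^{Cd(x,y)}f(x)$ and $\int|dd^cf|^2d\mu_x\le Cf(x)^2$.

{\rm(c)} If $\sigma_\lambda$ is a family of regular metrics as in Proposition \ref{pr:exist}(c), with $\del_\lambda\sigma_\lambda=dd^c\phi_\lambda$, then
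\[
\|\mu_x^{\lambda''}-\mu_x^{\lambda'}\|\le C\int_{\lambda'}^{\lambda''}\Big(\int|dd^c\phi_\lambda|^2d\mu_x^\lambda\Big)^{1/2}d\lambda .
\]
\end{lem}
\begin{proof}
In case (b), $f\le P_1f$ and $P_2f\le e^2f$. By (H1), $f(y)\le Cf(x)$ when $d(x,y)\le1$, and the first assertion follows by iteration. For both Hessian bounds it is now enough to treat $f$ with $|f|+|\Delta f|\le e^{\Lambda d(x,\cdot)}$, where $\Lambda=\Lambda(n)$.

From $f=P_1f-\int_0^1P_\tau\Delta f\,d\tau$, (H3) and (H4), we get $|\del f|\le Ce^{\Lambda d(x,\cdot)}$. By \eqref{eq:boch},
\[
|dd^cf|^2\le\Delta|\del f|^2+2|\del f|^2-2\re\langle\del\Delta f,\del f\rangle .
\]
For large $\kappa$, the $\mu_x$-integrals of the first two terms on the right are bounded by \eqref{eq:mu} and (H3). The integral of the last term against the heat kernel $p_\tau(x,\cdot)$ is
\[
2\int(\Delta f)^2p_\tau+2\int\Delta f\,\re\langle\del p_\tau,\del f\rangle\le Ce^{C\tau}(1+\tau^{-1/2}),
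\]
by (H3), (H4) and Cauchy--Schwarz. This is integrable against $e^{-\kappa\tau}d\tau$ for large $\kappa$, which proves (a) and (b).

For (c), let $g\in C_c^\infty$ with $|g|\le1$, and put $b=\kappa G_\kappa g$. Then $|b|\le1$, $|\Delta b|\le2\kappa$ and $(\kappa-\Delta)\del_\lambda b=-\langle dd^c\phi_\lambda,dd^cb\rangle$. By (a) and Cauchy--Schwarz, $|\del_\lambda b(x)|^2\le C\int|dd^c\phi_\lambda|^2d\mu_x^\lambda$. Integrate in $\lambda$ and take the supremum over $g$.
\end{proof}

\begin{prop}\label{pr:ell}
{\rm(a)} Given $p\in M$ and $D>0$, the balls $B_{\sigma_{j,s}}(p,D)$, where $s\in[t_0,S]$ and $p\in N_j$, lie in a fixed compact subset of $M$.

{\rm(b)} For each compact $K\subset M$ we have $C_K^{-1}\alpha\le\sigma_{j,s}\le C_K\alpha$ on $K$, for $s\in[t_0,S]$ and large $j$.
\end{prop}
\begin{proof}
As $j\to\infty$, the functions $F_{j,s}(p)$ decrease to a nonnegative concave function of $1/s$. The convergence is thus uniform on $[t_0,S]$, so
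\[
E_i=\sup\{F_{i,s}(p)-F_{j,s}(p):\ j>i,\ s\in[t_0,S]\}\longrightarrow0 .
\]
Fix $i<j$ and $s$, and write $\sigma_0=\sigma_{j,s}$. Let $\psi\ge0$ be a smooth convex function of $\rho$ which vanishes exactly on $\{\rho\le c_i\}$. For $\lambda\ge0$ solve
\[
\sigma_\lambda=\sigma_0+dd^cv_\lambda,\qquad\sigma_\lambda^n=e^{v_\lambda-\lambda\psi}\sigma_0^n .
\]
Then $\Ric\sigma_\lambda+\sigma_\lambda=\theta_j/s+\lambda dd^c\psi$, so $\sigma_\lambda$ is regular. The function $\phi_\lambda=\del_\lambda v_\lambda$ solves $(1-\Delta)\phi_\lambda=\psi$. Since $\psi$ is subharmonic, we have $\phi_\lambda\ge\psi$, and hence $0\le\Delta\phi_\lambda\le\phi_\lambda$. On $N_i$, $\sigma_\lambda^n$ is a subsolution for $(\theta_i,s)$, so $v_\lambda(p)\le E_i$ by Lemma \ref{le:comp}. In other words,
\begin{equation}
\int_0^\infty\phi_\lambda(p)\,d\lambda\le E_i .
\label{eq:small}
\end{equation}

Let $x\in B_{\sigma_0}(p,D)$ and put $y(\lambda)=\|\mu_x^\lambda-\mu_p^\lambda\|$. By (H1), both $\mu_x^0$ and $\mu_p^0$ dominate a definite multiple of the time one heat kernel measure based at $p$. Hence $y(0)\le2-2\delta$, with $\delta=\delta(n,D)>0$. On the other hand, \eqref{eq:mu} and Markov's inequality give $y(\lambda)\ge2-C/d_\lambda(x,p)$. Thus, as long as $y\le2-\delta$, we have $d_\lambda(x,p)\le C/\delta$, and so $\phi_\lambda(x)\le C_D\phi_\lambda(p)$ by Lemma \ref{le:green}(b). On any such interval $[0,\lambda]$, Lemma \ref{le:green}(b),(c) and \eqref{eq:small} give
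\[
y(\lambda)\le2-2\delta+C_D'E_i .
\]
Choose $i$ with $C_D'E_i<\delta$. By continuity, $y<2-\delta$ for all $\lambda$. Therefore $\int_0^\infty\phi_\lambda(x)\,d\lambda<\infty$. Since $\phi_\lambda(x)\ge\psi(x)$, this forces $\rho(x)\le c_i$. The same conclusion is trivial when $j\le i$, so (a) is proved.

By (a), the balls $B_{\sigma_{j,s}}(p,1)$ lie in a compact set, on which $0\le F_{j,s}\le C$ for large $j$. Also $-\Delta F_{j,s}\ge\tr_{\sigma_{j,s}}\alpha-n$. Lemma \ref{le:cut}, with $Z=F_{j,s}$ and $b=1-d(p,\cdot)^2$, gives $\sigma_{j,s}\ge c\alpha$ on $B_{\sigma_{j,s}}(p,1/2)$. The bound for $F_{j,s}$ then gives $\sigma_{j,s}\le C\alpha$ there. It follows that this ball contains a fixed neighbourhood of $p$, and (b) follows by covering $K$.
\end{proof}

Say that a family of functions on the $N_j$ is \emph{uniformly proper} if it is uniformly bounded below and, for each $L$, all its sublevel sets at height $L$ lie in one compact subset of $M$. By Proposition \ref{pr:ell}, the functions $d_{\sigma_{j,s}}(o,\cdot)$ are uniformly proper, and the $\sigma_{j,s}$-unit neighbourhoods of a compact set lie in a fixed compact set. Together with (H2), this shows:
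\begin{equation}
\text{if $g\ge0$ is uniformly proper, then so are $P_1g$, $G_1g$ and $G_2g$,}
\label{eq:proper}
\end{equation}
where the operators are those of $\sigma_{j,s}$, $s\in[t_0,S]$.

We next construct subsolutions which are much smaller than $\sigma_{j,S}^n$ at infinity.

\begin{prop}\label{pr:barrier}
There are subsolutions $\Omega_j$ for $(\theta_j,S)$ on $N_j$, with $\log(\Omega_j/\Omega)\in\calL$, such that the functions $\log(\sigma_{j,S}^n/\Omega_j)$ are nonnegative and uniformly proper, and $\Omega_j\ge c_K\Omega$ on each compact set $K$ for large $j$.
\end{prop}
\begin{proof}
Write $\sigma=\sigma_{j,S}$ and $d_o=d_\sigma(o,\cdot)$. By volume comparison there is $k=k(n)\ge2$ with $\int e^{-kd_o/2}\sigma^n\le C(n)$. Choose a smooth exhaustion function $\chi\ge0$ on $M$ with $\chi\le d_o/2k$ on $N_j$ for every $j$, and solve
\[
\sigma_v^n=e^{v+\chi}\sigma^n,\qquad\sigma_v=\sigma+dd^cv,\quad v\in\calL .
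\]
By \eqref{eq:logdet}, $v\le-G_1\chi$. Thus $-v$ is nonnegative and uniformly proper.

We first prove an integral estimate of Agmon type. Let $a=k^2$ and $m_l=\int e^{-av-kd_o}\sigma_v^l\wedge\sigma^{n-l}$. Since $v\in\calL$, these integrals converge and Stokes' theorem applies. With $\Xi=\sigma_v^l\wedge\sigma^{n-1-l}$, completing the square gives
\[
\begin{split}
m_{l+1}-m_l&=\int e^{-av-kd_o}\big(a\,dv\wedge d^cv+k\,d(d_o)\wedge d^cv\big)\wedge\Xi\\
&\ge-\frac14\int e^{-av-kd_o}\,d(d_o)\wedge d^c(d_o)\wedge\Xi\ \ge\ -\frac14m_l .
\end{split}
\]
By the equation and H\"older's inequality,
\[
(3/4)^nm_0\le m_n\le m_0^{1-1/a}\Big(\int e^{a\chi-kd_o}\sigma^n\Big)^{1/a},
\]
so $m_0\le C(n)$.

Put $\ell=\log(2-v)$, which is positive and uniformly proper. Let $x\in K$ and let $j$ be large. By Proposition \ref{pr:ell}(b), $d_o(x)\le C_K$ and $\vol B(x,1)\ge c_K$. The bound for $m_0$ then shows that $\ell\le L_K$ on half of $B(x,1)$, by volume, for some constant $L_K$. By (H2),
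\begin{equation}
\mu_x(\{\ell\le L_K\})\ge2\delta,\qquad\text{where }\delta=\delta(n)>0.
\label{eq:median}
\end{equation}

To turn this into a pointwise bound, we solve for $\lambda\in[0,1]$
\[
\sigma_\lambda=\sigma+dd^cv_\lambda,\qquad\sigma_\lambda^n=e^{2(v_\lambda+\lambda\ell)}\sigma^n .
\]
Since $\sigma_v>0$, we have $dd^c\ell\le\sigma/2-d\ell\wedge d^c\ell$, and therefore
\[
\Ric\sigma_\lambda+2\sigma_\lambda=\theta_j/S+\sigma-2\lambda dd^c\ell\ge\theta_j/S+2\lambda\,d\ell\wedge d^c\ell .
\]
So $\sigma_\lambda$ is regular, and \eqref{eq:lip} applies to $\phi_\lambda=-\del_\lambda v_\lambda$, which solves $(2-\Delta)\phi_\lambda=2\ell$. Integrating \eqref{eq:lip} and using \eqref{eq:mu}, we get $\int|dd^c\phi_\lambda|^2d\mu_x^\lambda\le C(n)/\lambda$. It follows that
\[
\|\mu_x^\lambda-\mu_x^0\|\le C(n)\lambda^{1/2},\qquad\int|\ell-\phi_\lambda(x)|\,d\mu_x^\lambda\le C(n)\lambda^{-1/2}.
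\]
The first bound is Lemma \ref{le:green}(c). The second follows from $\ell-\phi_\lambda=-\frac12\Delta\phi_\lambda$, the gradient bound in \eqref{eq:lip}, and \eqref{eq:mu}. Fix $\lambda=\lambda(n)>0$ so that the first bound is at most $\delta$. By \eqref{eq:median}, $\mu_x^\lambda(\{\ell\le L_K\})\ge\delta$, and the second bound gives $\phi_\lambda\le C_K$ on $K$.

Finally, \eqref{eq:logdet}, applied with respect to $\sigma_\lambda$ and to $\sigma$, gives
\[
-\lambda\phi_\lambda\le v_\lambda\le-2\lambda G_2\ell,
\]
where $G_2$ is the operator of $\sigma$. So $-v_\lambda$ is nonnegative, uniformly proper, and locally uniformly bounded for large $j$. Take $\Omega_j=2^{-n}e^{v_\lambda/2}\sigma^n$. This is a subsolution, because $\theta_j/S-\Ric\Omega_j=\frac12(\sigma+\sigma_\lambda)\ge\sigma/2$.
\end{proof}

\section{A priori bounds, II}
We now prove the main estimate.

\begin{prop}\label{pr:par}
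{\rm(a)} Given $p\in M$ and $D>0$, the balls $B_{\omega_j(t)}(p,D)$, where $t\in[2t_0,t_1]$ and $j$ is large, lie in a fixed compact subset of $M$.

{\rm(b)} For each compact $K\subset M$ we have $C_K^{-1}\alpha\le\omega_j(t)\le C_K\alpha$ on $K\times[2t_0,t_1]$, for large $j$.
\end{prop}

We shall produce a function with bounded gradient which is bounded below on balls and tends to zero at infinity, uniformly in $j$. Drop the index $j$ from $\omega_j$ and $\theta_j$, and let
\[
u=u_j+t\log(\Omega/\Omega_j)
\]
be the potential relative to $\Omega_j$. By \eqref{eq:mono}, \eqref{eq:concave} and Proposition \ref{pr:barrier}, on $[0,S]$ the function $u$ is nonnegative, concave in $t$, and locally uniformly bounded for large $j$. Moreover $u(t_0)$ is uniformly proper. Concavity gives $\dot u\le u/t$ and $Y_S[u]\ge u(S)\ge0$. Hence
\begin{equation}
-\frac{u}{S-t}\le\dot u\le\frac ut,\qquad\Big(1-\frac sS\Big)u\le Y_s[u]\le\frac st\,u\qquad(0<t\le s<S).
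\label{eq:udot}
\end{equation}

Let $A\ge2$ be a constant, to be chosen in Lemma \ref{le:drop}. Put
\[
W(t)=2A+u(t)/t,\qquad\ell=\log W(t_0).
\]
Then $W$ is nonincreasing in $t$ and $\ell$ is uniformly proper. Since $\theta-t\Ric\Omega_j>0$, we have $t\,dd^cW\le\omega$, and so
\begin{equation}
\omega-\lambda t\,dd^c\log W\ge\tfrac12\omega+\lambda t\,d\log W\wedge d^c\log W\qquad(0\le\lambda\le A).
\label{eq:room}
\end{equation}
By Proposition \ref{pr:exist}, for $\lambda\in[0,A]$ there is a tame flow $\omega^\lambda$ on $[t_0,S]$, given by a solution $u^\lambda$ of \eqref{eq:pot} with $\Theta=\Omega_j$ and
\[
u^\lambda(t_0)=u(t_0)-\lambda t_0\ell .
\]
These initial values are uniformly bounded below. Applying Lemma \ref{le:comp}(b), with a constant and with $u^\lambda$ as the function $w$, we get $-C\le u^\lambda\le u$.

The first lemma says that the perturbation is still visible at later times.

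\begin{lem}\label{le:drop}
If $A=A(n,t_0,S)$ is large, then the functions $u(t)-u^A(t)$, $t\in[t_0,t_1]$, are uniformly proper.
\end{lem}
\begin{proof}
Constants denoted by $C$ may depend on $A$. Define
\[
U(\tau)=u(\tau)-A\tau\log W(\tau)\quad(0<\tau\le t_0),\qquad U(\tau)=u^A(\tau)\quad(\tau\ge t_0).
\]
Then $U$ is continuous, $U(0+)=0$ and $-C\le U\le u$. Let $\omega_U=\theta-\tau\Ric\Omega_j+dd^cU$. For $\tau<t_0$ we have $\omega_U\ge\omega/2$ by \eqref{eq:room}, and $\tau|\dot W|\le CW$ by \eqref{eq:udot}. Hence, for all $\tau\ne t_0$,
\begin{equation}
\log\frac{\omega_U^n}{\tau^n\Omega_j}\ge\dot U+A\ell\,\mathbf 1_{\{\tau<t_0\}}-C .
\label{eq:source}
\end{equation}

Fix $t\in[t_0,t_1]$. Let $k=S/(S-t_1)$ and $0<\eps\le1/2k$, and put
\[
w(\tau)=\frac{1-k\eps}{t}\,e^{-\eps\tau/t},\qquad m=\int_0^tw\,d\tau,
\]
\[
f=\int_0^tw\,\dot U\,d\tau=w(t)U(t)+\frac\eps t\int_0^tw\,U\,d\tau .
\]
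We have $0\le1-m\le(k+1)\eps$, and hence $k\eps/t\ge(1-m)/S$. With $\alpha_j=\theta/S-\Ric\Omega_j$, we compute
\[
\begin{split}
\Gamma:={}&\theta/t-\Ric\Omega_j+dd^cf\\
={}&w(t)\omega_U(t)+\frac\eps t\int_0^tw\,\omega_U\,d\tau+\frac{k\eps}{t}\theta-(1-m)\Ric\Omega_j\\
\ge{}&\eps\Big(\int_0^tw\,\frac{\omega_U}{t}\,d\tau+(1-m)\alpha_j\Big).
\end{split}
\]
The last bracket is an average of positive forms. Use concavity of $\log\det$, the inequality $\alpha_j^n\ge\Omega_j$, and \eqref{eq:source}. Since $\int_0^{t_0}w\ge\delta:=t_0/4S$, we obtain
\[
\log(\Gamma^n/\Omega_j)\ge f+\delta A\ell+n\log\eps-C .
\]

Now let $\sigma=\sigma_{j,t}$ and $F=\log(\sigma^n/\Omega_j)$. In the rest of this proof $\Delta$, $P_\tau$ and $G_1$ refer to $\sigma$. We have $\Gamma=\sigma+dd^c(f-F)$, so \eqref{eq:logdet} gives $(1-\Delta)(f-F)\le-\delta A\ell-n\log\eps+C$. By the maximum principle,
\[
f-F\le-\delta A\,G_1\ell-n\log\eps+C .
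\]
On the other hand, $U\ge-C$ and $U(t)\le tW(t_0)$, so $f\ge U(t)/t-C\eps W(t_0)-C$. These two inequalities hold everywhere for each $\eps$. At a given point we may therefore choose $\eps=1/(2kW(t_0))$, and we conclude that
\begin{equation}
V:=U(t)/t-F\le-\delta A\,G_1\ell+n\ell+C .
\label{eq:V}
\end{equation}

Since $\sigma+dd^cV=\omega_U(t)/t>0$, we have $\Delta V\ge-n$, and so $V\le P_1V+n$. By (H1),
\[
P_1G_1\ell=\int_0^\infty e^{-\tau}P_{1+\tau}\ell\,d\tau\ge c(n)P_1\ell .
\]
Choose $A$ with $c(n)\delta A\ge n+1$. Applying $P_1$ to \eqref{eq:V} then gives $V\le C-P_1\ell$. Finally, $tF\le u(t)$ by \eqref{eq:mono}, so $u(t)-u^A(t)\ge t_0P_1\ell-C$. The lemma follows from \eqref{eq:proper}.
\end{proof}

We now work on $[t_0,t_1]$, with the operator $\Box$ of $\omega^\lambda$. For tame $g$, let $\calK g$ be the tame solution of $\Box\calK g=g$ which vanishes at $t_0$. The operator $\calK$ preserves positivity. Define
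\[
Y^\lambda=Y_{t_2}[u^\lambda],\qquad B^\lambda=\calK(e^{-Y^\lambda}),\qquad B=B^0 .
\]

\begin{lem}\label{le:B}
We have $0\le B\le C$, $0\le\Box B\le C$ and $|\del B|\le C$. For each $\eps>0$ there is a compact subset of $M$ outside of which $B\le\eps$, for all $j$ and all $t\in[t_0,t_1]$.
\end{lem}
\begin{proof}
The function $\phi^\lambda=-\del_\lambda u^\lambda$ satisfies $\Box\phi^\lambda=0$ and $\phi^\lambda(t_0)=t_0\ell$, so it is nonnegative. By \eqref{eq:room}, $|\del\phi^\lambda|^2\le t_0/\lambda$ at time $t_0$. From \eqref{eq:pboch}, and by differentiating $\Box\phi^\lambda=0$ in $\lambda$, we get
\begin{equation}
|\del\phi^\lambda|^2+\calK|dd^c\phi^\lambda|^2\le\frac{t_0}{\lambda},\qquad
0\le\del_\lambda\phi^\lambda=\calK|dd^c\phi^\lambda|^2\le\frac{t_0}{\lambda}.
\label{eq:phi}
\end{equation}
Therefore, for $0<\lambda\le1$,
\begin{equation}
\frac{u-u^A}{A}-t_0\log\frac A\lambda\ \le\ \phi^\lambda\ \le\ u^\lambda-u^{\lambda+1}\ \le\ u^\lambda+C .
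\label{eq:phi2}
\end{equation}

Next we bound $Y^\lambda$ from below. At time $t_0$, \eqref{eq:room} gives $\dot u^\lambda\ge\dot u-n\log2$. By \eqref{eq:udot}, at that time $Y_{t_3}[u^\lambda]\ge cu-\lambda t_0\ell-C\ge-C'$. By \eqref{eq:Y}, $\Box Y_s[u^\lambda]\ge-C$ for $0\le s\le S$, so $Y_{t_3}[u^\lambda]\ge-C$ throughout $[t_0,t_1]$. It follows that
\begin{equation}
Y^\lambda=\frac{(t_3-t_2)u^\lambda+(t_2-t)Y_{t_3}[u^\lambda]}{t_3-t}\ge cu^\lambda-C .
\label{eq:Ylow}
\end{equation}
Thus $g=e^{-Y^\lambda}$ and $B^\lambda$ are bounded. Also $\Box g^2\le C-4|\del g|^2$, so $\calK|\del g|^2\le C$. By \eqref{eq:pboch},
\[
\Box\big(e^{-t}|\del B^\lambda|^2\big)\le e^{-t}\big(|\del g|^2-|dd^cB^\lambda|^2\big),
\]
and hence
\begin{equation}
|\del B^\lambda|^2+\calK|dd^cB^\lambda|^2\le C .
\label{eq:Bhess}
\end{equation}
This proves the first assertion.

Differentiating $\Box B^\lambda=g$ in $\lambda$ and using $\phi^\lambda\ge0$, we find
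\[
\begin{split}
\Box\,\del_\lambda B^\lambda&=\langle dd^c\phi^\lambda,dd^cB^\lambda\rangle+g\big(\phi^\lambda+(t_2-t)\Delta\phi^\lambda\big)\\
&\ge-\lambda^{1/2}|dd^c\phi^\lambda|^2-\lambda^{-1/2}\big(|dd^cB^\lambda|^2+C\big).
\end{split}
\]
By \eqref{eq:phi} and \eqref{eq:Bhess}, $\del_\lambda B^\lambda\ge-C\lambda^{-1/2}$. This is integrable at $\lambda=0$, and so
\[
B\le B^\lambda+C\lambda^{1/2}.
\]
For $0<\lambda\le1$, \eqref{eq:phi2} and \eqref{eq:Ylow} give $g\le Ce^{-c\phi^\lambda}$. By \eqref{eq:phi}, the function $E=\exp(C't/\lambda-c\phi^\lambda)$ satisfies $\Box E\ge E\ge e^{-c\phi^\lambda}$ if $C'$ is large. Hence $B^\lambda\le CE$. Using \eqref{eq:phi2} once more, we arrive at
\[
B\le C\lambda^{1/2}+C_\lambda\exp\big(-c(u-u^A)/A\big).
\]
Choose $\lambda$ so that the first term is at most $\eps/2$, and apply Lemma \ref{le:drop}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:par}]
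By Duhamel's formula, $B(t)=\int_{t_0}^tb_\tau(t)\,d\tau$, where $b_\tau$ is the tame solution of $\Box b_\tau=0$ with $b_\tau(\tau)=e^{-Y^0(\tau)}$. We have $b_\tau\le C_1-1$ for some constant $C_1$. Since $\Box e^{-Y^0-Ct}\le0$, we also have $b_\tau(t)\ge ce^{-Y^0(t)}$. By \eqref{eq:udot}, it follows that $b_\tau\ge c_K$ on $K$, and that $B\ge c_K$ on $K\times[2t_0,t_1]$, for large $j$.

We use the gradient estimate of Hamilton and Zhang \cite{Zh}. A positive solution of $\Box b=0$ satisfies $\Box(|\del b|^2/b)\le0$ and $\Box(b\log b)=-|\del b|^2/b$. Apply Lemma \ref{le:mp} to $(t-\tau)|\del b|^2/b+b\log(b/C_1)$ with $b=b_\tau+\eps$, and let $\eps\to0$. This gives
\[
(t-\tau)|\del\log b_\tau|^2\le\log(C_1/b_\tau).
\]
So $\sqrt{\log(C_1/b_\tau)}$ is uniformly Lipschitz for $\tau\le3t_0/2$ and $t\ge2t_0$. Therefore $B(t)\ge c(p,D)>0$ on $B_{\omega(t)}(p,D)$, and (a) follows from Lemma \ref{le:B}.

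For (b), apply Lemma \ref{le:cut} on $[t_0,t_1]$ with $b=B-c_K/2$ and $Z=Y_S[u_j]$. By Lemma \ref{le:B}, $b\le0$ outside a fixed compact set, and $b<0$ at $t_0$. By \eqref{eq:Y}, $\Box Z\ge S\tr_\omega\alpha-C$, and by concavity $0\le Z\le Su_j/t_0$. Hence $\omega\ge c\alpha$ on $K\times[2t_0,t_1]$. The upper bound follows from \eqref{eq:mono} and
\begin{equation}
\omega_j^n=t^ne^{\dot u_j}\Omega\le t^ne^{u_j/t}\Omega .
\label{eq:volume}
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequality $T'\le T$ is Lemma \ref{le:sharp}, so assume $T>0$. Let $q_j$ be a smooth convex function on $(-\infty,c_j)$ which vanishes on $(-\infty,c_{j-1}]$ and has $q_j''(x)=(c_j-x)^{-3}$ near $c_j$. Then
\[
\theta_j=\omega_0+dd^c(q_j\circ\rho)
\]
is a model form on $N_j$, which dominates $\omega_0$ and equals it on $N_{j-1}$. So these forms are an approximating sequence for $\omega_0$. The preceding results apply with any $S_*<T$. By uniqueness of tame flows, $\omega_j$ does not depend on $S_*$ or $\Omega$, and it exists on $[0,T)$. Proposition \ref{pr:par} bounds $\omega_j$ above and below on compact subsets of $M\times(0,T)$.

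We need these bounds also near $t=0$. Given a compact set $K$, choose $\chi\in C_c^\infty(M)$ equal to one on $K$, with support $K'$. Let $j$ be large, and let $b$ be the tame solution of $\Box b=0$ with $b(0)=\chi$. Then $|b|+|\del b|\le C$ by \eqref{eq:pboch}. The function $Z=Y_0[u_j]=u_j-t\dot u_j$ vanishes at $t=0$ and satisfies $\Box Z=\tr_{\omega_j}\theta_j\ge c|\Delta\chi|$. Hence $|b-\chi|\le CZ$. For $2t\le S$, concavity gives $t\dot u_j(t)\ge u_j(2t)-u_j(t)\ge-u_j(t)$. Thus, for a fixed $i$ with $K'\subset N_i$,
\[
0\le Z\le2u_j,\qquad u_j\le u_i\le Ct-nt\log t\quad\text{on }K'.
\]
So there is $t_K>0$, independent of $j$, such that $|b-\chi|\le1/4$ on $K'\times[0,t_K]$. Lemma \ref{le:cut}, applied with the cutoff $b-1/2$, gives $\omega_j\ge c\alpha$ on $K\times[0,t_K]$. By \eqref{eq:volume}, $\omega_j\le C\alpha$ there as well.

The local estimates of Step 4 in the proof of Proposition \ref{pr:exist} now show that a subsequence of the $\omega_j$ converges, smoothly on compact subsets of $M\times[0,T)$, to a solution $\omega$ of \eqref{eq:krf}. Let $t>0$. A path from $p$ of $\omega(t)$-length less than $D$ has $\omega_j(t)$-length less than $D$ for large $j$ in this subsequence. By Proposition \ref{pr:par}(a), $B_{\omega(t)}(p,D)$ is relatively compact, so $\omega(t)$ is complete. Finally, by Lemma \ref{le:comp}(b), the potential of $\omega'$ relative to $\Omega$ is at most $u_j$ on $N_j$. Letting $j\to\infty$ gives \eqref{eq:maximal}.
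\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
The volume form $\Omega=h^n$ is a subsolution for $(0,s)$ for every $s$, so $T=\infty$. By \eqref{eq:concave}, $t^{-n}\omega(t)^n$ is nonincreasing in $t$. Let $\Omega_\infty$ be its pointwise limit.

Let $k_i$ increase to $\infty$. Choose an increasing sequence $j(i)$ such that the flows $k_i^{-1}\omega_{j(i)}(k_it)$ and $k_i^{-1}\omega(k_it)$ differ by at most $1/i$ in $C^i(\overline{N_i}\times[1,2])$. The forms $\theta_{j(i)}/k_i$ on $N_{j(i)}$ are an approximating sequence for $\eta=0$, and their tame flows are $k_i^{-1}\omega_{j(i)}(k_it)$. Apply Proposition \ref{pr:par} with $t_0=1/4$, $t_1=2$ and $S_*=3$. As in the previous proof, a subsequence of $k_i^{-1}\omega(k_it)$ converges smoothly on compact subsets of $M\times[1,2]$ to a flow $\hat\omega(t)$ of complete metrics.

The volume form of $\hat\omega(t)$ is $t^n\Omega_\infty$, so its scalar curvature is $-n/t$. The identity $\Box R=|\Ric|^2$ then gives $|\Ric|^2=R^2/n$, and hence $\Ric\hat\omega=-\hat\omega/t$. Thus $\omega_\infty:=\hat\omega(1)=-\Ric\Omega_\infty$ is a complete K\"ahler--Einstein metric which does not depend on the sequence $k_i$. It follows that $t^{-1}\omega(t)\to\omega_\infty$. By Yau's Schwarz lemma \cite{Ya,CY}, $M$ has at most one complete K\"ahler metric with $\Ric\omega=-\omega$, so the limit does not depend on $\omega_0$.
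\end{proof}

\section{Appendix: maximum principles and heat kernel bounds}
The first lemma uses the notation of \S3. It requires no curvature bound and does not assume completeness.

\begin{lem}\label{le:mp}
Let $\kappa>0$. For a tame metric, $(\kappa-\Delta)f\le0$ and $f\le r^C$ imply $f\le0$. Along a tame flow, $\Box f\le0$ and $f\le r^C$ imply $f\le0$, provided this holds initially. Moreover, the equations $(\kappa-\Delta)f=g$ and $\Box f=g$ have unique tame solutions when $g$, and in the second case the initial data, are tame.
\end{lem}
\begin{proof}
Write the metric as $\beta+dd^cv$. On $\{r\le2L\}$ we have $|v|\le C\log L$, and $-\Delta v$, respectively $\Box v$, is at least $c\tr\gamma-C\log L$. Let $k$ be a smooth convex function with $k=0$ on $[0,1]$ and $k(2)=1$. Then $dd^c\,k(r/L)\le CL^{-2}\gamma$ on $\{r\le2L\}$. For suitable $C_1$ and $C_2$, the function
\[
E=k(r/L)+C_1L^{-2}\big(v+C_2(1+t)\log L\big),
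\]
with $t=0$ in the elliptic case, is thus a nonnegative supersolution on $\{r\le2L\}$. It is at least one where $r=2L$, and for large $L$ it is at most $1/L$ where $r\le L$. By the maximum principle on compact sets, $m(L)=\sup_{r\le L}f_+$ satisfies $m(L)\le m(2L)/L$. Since $m$ grows at most polynomially, iteration gives $m=0$.

For existence, solve the Dirichlet problem with zero boundary values on an exhaustion of $N$, cutting off the initial data, and extend the solutions by zero. The same comparison shows that $m(L)=\sup_{r\le L}|f|$ satisfies $m(L)\le L^C+m(2L)/L$. Iteration gives a polynomial bound which is uniform over the exhaustion. Schauder estimates, rescaled as in Step 4 of Proposition \ref{pr:exist}, then give a tame limit.
\end{proof}

\begin{lem}\label{le:cut}
Let $K\subset M$ be compact and let $\omega$ be a K\"ahler--Ricci flow on a neighbourhood of $K$ for $t\in[t',t'']$. Let $b$ and $Z$ be functions such that $b\le0$ on $\del K\times[t',t'']$, and such that wherever $b>0$ in $K$,
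\[
b,\ |\del b|^2,\ \Box b,\ |Z|\le C_0,\qquad\Box Z\ge C_0^{-1}\tr_\omega\alpha-C_0 .
\]
If $b_+^2\tr_\omega\alpha\le C_0$ at time $t'$, then $b_+^2\tr_\omega\alpha\le C(C_0,\alpha,K)$ on $K\times[t',t'']$. The same holds, with $\Box=-\Delta$ and no initial condition, for a fixed metric with $\Ric\omega\ge-\omega$. In that case the bound for $\Box b$ may be taken in the barrier sense.
\end{lem}
\begin{proof}
The elliptic and parabolic Schwarz inequalities \cite{Ya,ST} give $\Box\log\tr_\omega\alpha\le C(\tr_\omega\alpha+1)$ on $K$. Also $\Box\log b\le Cb^{-2}$. Consider $\log(b^2\tr_\omega\alpha)-AZ$ on $\{b>0\}$, with $A$ large. At a maximum with $t>t'$ we have $0\le-\tr_\omega\alpha+Cb^{-2}$. Since $Z$ is bounded, the lemma follows.
\end{proof}

Finally, let $\sigma$ be a complete K\"ahler metric with $\Ric\sigma\ge-2\sigma$, with heat semigroup $P_\tau=e^{\tau\Delta}$ and heat kernel $p_\tau$. The following estimates are standard. The constants depend only on $n$ and the indicated parameters.

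\begin{itemize}
\item[(H1)] $P_1g(y)\le C_DP_\tau g(x)$ for $g\ge0$, $d(x,y)\le D$ and $2\le\tau\le3$.
\item[(H2)] $p_\tau(x,y)\ge c/\vol B(x,1)$ for $d(x,y)\le1$ and $1\le\tau\le2$.
\item[(H3)] $P_\tau1=1$, and $P_\tau\big(e^{\Lambda d(x,\cdot)}\big)(x)\le C_\Lambda e^{C_\Lambda\tau}$ for $\Lambda,\tau>0$.
\item[(H4)] $\int|\del_yp_\tau(x,y)|^2p_\tau(x,y)^{-1}\,dy\le C(1+1/\tau)$ for $\tau>0$, and $|\del P_\tau g|^2\le C\tau^{-1}P_\tau(g^2)$ for $0<\tau\le1$.
\end{itemize}

Here (H1) and (H2) are the Li--Yau Harnack inequality and heat kernel lower bound \cite{LY,SC}, and (H3) follows from Laplacian comparison. The first part of (H4) is obtained by integrating the Li--Yau gradient estimate against $p_\tau$. The second is the reverse local Poincar\'e inequality \cite[\S4.7]{BGL}.

\end{document}
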